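\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\OmS}{\Omega_{\rm S}}
\newcommand{\OmC}{\Omega_{\rm C}}
\newcommand{\OmT}{\Omega_{\rm tot}}
\newcommand{\HS}{\mathcal{H}_{\rm S}}
\newcommand{\gC}{g_{\rm Coulomb}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}

\title{Trapped centers, intersection cohomology,\\
and a proof of the Coulomb branch formula for quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
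\maketitle

\begin{abstract}
The Coulomb branch formula of Manschot, Pioline and Sen expresses the refined
BPS index of a quiver through single-centered invariants. For generic
superpotential, these invariants are conjectured to depend neither on the
Fayet--Iliopoulos parameters nor on the angular momentum fugacity $y$. We prove
this for all quivers and all dimension vectors, the index being defined by
vanishing cycle cohomology. The single-centered states are identified with the
vanishing cycles of the superpotential on the intersection complex of the moduli
space of semisimple representations, so their index is a non-negative integer.
The proof places the centers in a harmonic trap, where the virial theorem turns
the `minimal modification hypothesis' into a regularity condition at $y=0$. We
then establish this condition on the Higgs branch. We also show that the formula
decomposes into characters of genuine $SU(2)$ representations.
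\end{abstract}

\section{Introduction}

BPS states in four-dimensional theories with $\mathcal N=2$ supersymmetry often
admit two descriptions, as multi-centered solutions and as cohomology classes on
a quiver moduli space \cite{Denef}. The first description led Manschot, Pioline
and Sen to the Coulomb branch formula \cite{MPS11,MPS12,MPS13}, which is the
central statement of the lectures \cite{Corfu} and is spelled out in
\cite{MPS14}. It writes the refined index $\Omega(\gamma;\zeta;y)$ as a sum over
collinear configurations of centers, each weighted by a single-centered
invariant $\OmS(\alpha)$. When the quiver has oriented cycles, the centers can
approach each other indefinitely \cite{DenefMoore}, and the sum is corrected by
a prescription known as the minimal modification hypothesis. The formula can
always be solved for the $\OmS$. The conjecture is that, for generic
superpotential, the solution is independent of the Fayet--Iliopoulos (FI)
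parameters $\zeta$ and of the fugacity $y$, as expected for black holes with an
$AdS_2$ horizon.

The conjecture is known for quivers without oriented cycles \cite{MPS13} and for
Abelian necklace quivers \cite{Bena,LWY,MPS12}, and it has been tested on
further examples. Beaujard, Mondal and Pioline \cite{BMP} recovered the
structure of the formula for Abelian quivers by a steepest descent analysis of
the Witten index, and for necklaces they related part of the scaling
contributions to the invariants for trivial stability. As they point out, the
$\OmS$ still lacked an independent definition. A different expansion of the
index, in terms of attractor invariants \cite{AP}, has been proved
\cite{AB,Mozgovoy}. Attractor invariants include scaling configurations and in
general depend on $y$, so this does not settle the question.

In this article we prove the conjecture for arbitrary quivers, including
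non-Abelian and non-primitive dimension vectors. Let $X_\gamma$ be the moduli
space of semisimple representations of dimension $\gamma$, without F-term
constraints. Let $\cI_\gamma$ be its intersection complex if simple
representations exist, and zero otherwise, and let $\phi_W$ be the vanishing
cycle functor of the superpotential $W$. Our results are as follows:
\begin{itemize}
\item[i)] For every $W$, the Coulomb branch formula holds in every chamber, with
$\OmS(\gamma;y)$ equal to the Poincar\'e polynomial of
\begin{equation}\label{defHS}
\HS(\gamma)=H^*(X_\gamma,\phi_W\cI_\gamma)\ .
\end{equation}
\item[ii)] If $W$ has no flat directions, as is the case for generic $W$, then
$\HS(\gamma)$ lies in degree zero. Hence $\OmS(\gamma)$ is a non-negative
integer, independent of $y$ and $\zeta$. The refinement to Hodge numbers holds
as well.
\item[iii)] The correction terms in the minimal modification hypothesis are
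independent of $\zeta$. The multi-centered configurations of each permutation
symmetry type contribute the character of a genuine $SU(2)$ representation.
\end{itemize}
Since the Higgs branch need not be smooth, we define the index by vanishing
cycle cohomology, as is standard in Donaldson--Thomas theory \cite{KS10,DM}. Its
relation to ordinary cohomology is recalled in \S\ref{sec_index}.

In Section~\ref{sec_coulomb} we characterize the Coulomb branch formula by a
condition at $y=0$, of the kind which defines Kazhdan--Lusztig polynomials
\cite{KL}. We build on the deformation invariance of signed counts of collinear
solutions \cite{Sen,MPS13}; the new ingredient is the trap.

In Section~\ref{sec_higgs} we establish this condition for sheaves on
$X_\gamma$, using the integrality and wall-crossing theorems of
Meinhardt--Reineke and Davison--Meinhardt \cite{MR,DM}. For symmetric quivers,
which have no walls, \eqref{defHS} is the BPS cohomology of \cite{DM}. Davison
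\cite{Davison} showed that it lies in degree zero when the Jacobi algebra is
finite-dimensional, by a support argument which we reuse. Our contribution is to
identify \eqref{defHS} with the single-centered states of a non-symmetric
quiver. Section~\ref{sec_app} proves iii), locates these states in the
cohomology of the Higgs branch, and works out an example.

\section{The Coulomb branch formula from centers in a trap}\label{sec_coulomb}

In this section only the charge lattice matters. We state the Coulomb branch
formula, and then replace it by an equivalent condition which makes no reference
to collinear solutions.

\subsection{Generalities}

Let $\Gamma=\IZ^K$ carry an antisymmetric integer pairing
$\langle\,,\rangle$. We fix an arbitrary $\gamma_{\max}\in\IN^K$, and by a
charge we mean a non-zero $\gamma\in\IN^K$ with $\gamma\le\gamma_{\max}$
componentwise. We also fix a linear form $\rho$ which is positive on charges.
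The FI parameters are a linear form $\zeta$, with slope
$\mu(\gamma)=\zeta(\gamma)/\rho(\gamma)$. We take $\zeta$ generic, meaning that
only proportional charges have the same slope; every chamber contains such a
point. In a state of total charge $\gamma$, a constituent $\alpha_i$ has FI
parameter $c_i=\zeta(\alpha_i)-\mu(\gamma)\rho(\alpha_i)$. We abbreviate
\begin{equation}
\alpha_{ij}=\langle\alpha_i,\alpha_j\rangle\ ,\qquad \kappa=y^{-1}-y\ .
\end{equation}

Indices will take values in $\Lambda(y)=\Lambda\otimes\IQ(y)$, where $\Lambda$
is a commutative $\IQ$-algebra with Adams operations. These are ring
endomorphisms $\psi_m$ with $\psi_1=1$ and $\psi_m\psi_n=\psi_{mn}$, extended by
$\psi_m y=y^m$. An element is \emph{symmetric} if it is invariant under
$y\to1/y$, and it is $O(y)$ if it vanishes at $y=0$. To a family of indices
$\Omega(\gamma)\in\Lambda(y)$ we attach the rational indices
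\begin{equation}\label{rational}
\bar\Omega(\gamma)=\sum_{m|\gamma}\frac{y-y^{-1}}{m(y^m-y^{-m})}\,
\psi_m\Omega(\gamma/m)
\end{equation}
and the Kontsevich--Soibelman product \cite{KS08}
\begin{equation}\label{defA}
\cA[\Omega,\zeta]=\prod_\mu^{\nearrow}
\exp\Big(\frac1\kappa\sum_{\mu(\gamma)=\mu}\bar\Omega(\gamma)\,x^\gamma\Big)
=1+\sum_\gamma\cA_\gamma[\Omega,\zeta]\,x^\gamma\ .
\end{equation}
Here slopes increase from left to right,
$x^\alpha x^\beta=(-y)^{\langle\alpha,\beta\rangle}x^{\alpha+\beta}$, and
$x^\gamma=0$ unless $\gamma\le\gamma_{\max}$. The relation is triangular:
$\kappa\cA_\gamma-\Omega(\gamma)$ depends only on the $\Omega(\beta)$ with
$\beta<\gamma$.

\subsection{Collinear solutions and the minimal modification}\label{sec_def}

For a real antisymmetric $n\times n$ matrix $a$ and positions
$z_1<\dots<z_n$, set
\begin{equation}\label{virial0}
f_i(z)=\sum_{j\ne i}\frac{a_{ij}}{|z_i-z_j|}\ ,\qquad\text{so that}\qquad
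\sum_i f_i=0\ ,\quad \sum_i z_if_i=-\sum_{i<j}a_{ij}\ .
\end{equation}
This is the gradient of $V=-\sum_{i<j}a_{ij}\log(z_j-z_i)$. We call $a$
\emph{regular} if $\sum_{k<l}a_{i_ki_l}\neq0$ for every sequence $(i_k)$ of two
or more distinct indices. For regular $a$ the centers cannot collide:
\begin{equation}\label{nocollision}
\text{if $f(z)$ stays bounded, the gaps $z_{i+1}-z_i$ stay away from zero.}
\end{equation}
Otherwise, take a sequence along which all gaps converge in $[0,\infty]$, and a
maximal interval $B$ of at least two centers whose gaps tend to zero. The forces
$f_i^B$ internal to $B$ are then bounded. For $b\in B$ the sum
$\sum_{i\in B}(z_i-z_b)f^B_i$ therefore tends to zero, whereas it equals
$-\sum_{i<j\in B}a_{ij}\ne0$ by \eqref{virial0}.

If the $k$-th gap tends to infinity, then $f_1+\dots+f_k\to0$. Thus $f$, viewed
as a map from configurations modulo translation to the hyperplane $\sum c_i=0$,
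is proper away from the walls $c_1+\dots+c_k=0$, $k<n$. Let $F(a,c)$ be its
degree at $c$. At a regular value, this counts the solutions of $f(z)=c$ with
the sign of the Hessian determinant of $V$. The Coulomb index of the charges
$\alpha_1,\dots,\alpha_n$ is built from \cite[\S2.2]{MPS14}
\begin{equation}\label{defg}
g(a,c)=\kappa^{1-n}\sum_{\sigma\in S_n}F(a^\sigma,c^\sigma)\,
(-y)^{\sum_{i<j}\alpha_{\sigma(i)\sigma(j)}}\ ,
\end{equation}
where $a^\sigma_{ij}=a_{\sigma(i)\sigma(j)}$, $c^\sigma_i=c_{\sigma(i)}$, and
$g=1$ for $n=1$. The reflection $z\to-z$ reverses the ordering and multiplies
$F$ by $(-1)^{n-1}$, so $g$ is symmetric.

In \eqref{defg}, $a_{ij}=\alpha_{ij}+\eta_{ij}$ is a small regular deformation
of the pairing, and $c$ is a small generic deformation of the FI parameters. We
shall see that the second deformation has no effect. In \cite{MPS13,MPS14} one
chooses $\eta$ and argues that the final answer is independent of the choice. To
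have a definition which does not rely on this, we average over $\eta$. A
\emph{deformation rule} assigns to each tuple of charges, of sum at most
$\gamma_{\max}$, a random antisymmetric matrix $\eta$ such that
\begin{itemize}
\item[i)] almost surely, $\sum_{i<j}|\eta_{ij}|<1$ and $a$ is regular;
\item[ii)] the assignment commutes with relabelling, and the restrictions of
$\eta$ to disjoint sub-tuples are independent and follow the rule for those
sub-tuples.
\end{itemize}
Small independent uniform $\eta_{ij}$ give one example. The two-step
prescription of \cite[\S2.5]{MPS14}, with the ordering and the magnitudes in its
second step drawn uniformly at random, gives another. For Abelian quivers a
single generic deformation of the pairing is a rule, and no averaging occurs. We
define $\gC(\alpha_1,\dots,\alpha_n;\zeta)$ as the average of \eqref{defg}. The
final answer will be the same for all rules.

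Let $\Lambda_{\rm u}=\IQ[s_{\beta,m}]$, with
$\psi_k s_{\beta,m}=s_{\beta,km}$. The variable $s_{\beta,m}$ stands for
$\OmS(\beta;y^m)$. The Coulomb branch formula defines
$\OmC(\gamma;\zeta)\in\Lambda_{\rm u}(y)$ through \eqref{rational} and
\begin{align}
\bar\Omega_{\rm C}(\gamma;\zeta)&=\sum_{n\ge1}\frac1{n!}
\sum_{\alpha_1+\dots+\alpha_n=\gamma}\gC(\alpha_1,\dots,\alpha_n;\zeta)
\prod_{i=1}^n\bar\Omega_{\rm tot}(\alpha_i)\ ,\label{CBF}\\
\OmT(\alpha)&=s_{\alpha,1}+\sum_{\sum m_i\beta_i=\alpha}
H(\{\beta_i\};\{m_i\};y)\prod_i s_{\beta_i,m_i}\ .\label{defH}
\end{align}
The minimal modification hypothesis requires that each $H$ be symmetric and
$O(y)$, and that $\OmC(\gamma;\zeta)$ be a Laurent polynomial in $y$. This fixes
$H$ recursively, because a symmetric rational function is, in a unique way, the
sum of a symmetric Laurent polynomial and a symmetric function which is $O(y)$.
For now we compute $H$ at the given $\zeta$. We show in \S\ref{sec_pos} that it
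is independent of $\zeta$ and vanishes for fewer than three $\beta_i$, as
postulated in \cite[\S2.3]{MPS14}.

\subsection{Centers in a harmonic trap}

Keep $a$ regular, and add the potential $\frac\epsilon2\sum\rho_iz_i^2$ to $V$,
where $\epsilon>0$ and $\rho_i=\rho(\alpha_i)$. The equilibrium conditions
become
\begin{equation}\label{trap}
f_i(z)+\epsilon\rho_iz_i=c_i\ ,\qquad z_1<\dots<z_n\ ,
\end{equation}
where $c\in\IR^n$ is now unconstrained. By \eqref{virial0}, solutions obey the
virial identity
\begin{equation}\label{virial}
\epsilon\sum_i\rho_iz_i^2-\sum_ic_iz_i=\sum_{i<j}a_{ij}\ .
\end{equation}
Together with \eqref{nocollision}, this confines them to a compact set of
configurations when $(\epsilon,c)$ ranges over a compact subset of
$\IR_{>0}\times\IR^n$. Their signed number $D(a)$, defined as a degree, is
therefore independent of $\epsilon$ and $c$. Taking $c=0$ in \eqref{virial}, we
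find
\begin{equation}\label{Dvanish}
D(a)=0\qquad\text{if}\qquad\sum_{i<j}a_{ij}<0\ .
\end{equation}
For two centers, for instance, $D$ is $1$ if $a_{12}>0$ and $0$ otherwise.

We now open the trap. For a non-empty set $B$ of centers, put
\[
\rho_B=\sum_{i\in B}\rho_i\ ,\qquad \mu_c(B)=\frac1{\rho_B}\sum_{i\in B}c_i\ ,
\qquad c^B=\big(c_i-\mu_c(B)\rho_i\big)_{i\in B}\ .
\]
Assume that disjoint sets have different $\mu_c$. We claim that
\begin{equation}\label{cluster}
D(a)=\sum_{k\ge1}\ \sum_{\substack{B_1,\dots,B_k\\ \mu_c(B_1)<\dots<\mu_c(B_k)}}\
\prod_{l=1}^kF(a|_{B_l},c^{B_l})\ ,
\end{equation}
where the sum runs over decompositions of $(1,\dots,n)$ into consecutive
intervals.

Both sides are locally constant in $c$, so by Sard's theorem we may assume that
each $c^B$ is a regular value of $f^B$. Consider solutions of \eqref{trap} with
$\epsilon\to0$. Multiplying \eqref{virial} by $\epsilon$ shows that
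$\epsilon z$ is bounded. Hence $f(z)$ is bounded, and no gap tends to zero.
Along a subsequence, the divergent gaps cut the centers into intervals $B_l$,
the other gaps converge, and $\epsilon z_i\to u_l$ for $i\in B_l$, with
$u_1\le\dots\le u_k$. The limit of \eqref{trap} is
$f_i^{B_l}+\rho_iu_l=c_i$. Summing over $B_l$ gives $u_l=\mu_c(B_l)$, so the
limit is one of the finitely many configurations counted on the right of
\eqref{cluster}.

Conversely, near such a configuration write $z_i=u_l/\epsilon+w_i$ for
$i\in B_l$, with $\sum_{i\in B_l}\rho_iw_i=0$. The forces between different
clusters are $\epsilon a_{ij}/|u_l-u_{l'}+\epsilon(w_i-w_j)|$, so \eqref{trap}
extends smoothly to $\epsilon=0$. In the coordinates $u_l+w_i$, its Jacobian at
$\epsilon=0$ is the symmetric matrix of the non-degenerate quadratic form
\[
\sum_l\big(V_{B_l}''(\delta w,\delta w)+\rho_{B_l}\,\delta u_l^2\big)\ .
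\]
The implicit function theorem gives exactly one nearby solution for small
$\epsilon>0$. The change to the coordinates $z_i$ has determinant
$\epsilon^{-k}>0$, so the sign of this solution is the product of the signs of
the clusters. This proves \eqref{cluster}.

To sum over orderings, introduce symbols $e_B$ for $B\subset\{1,\dots,n\}$, and
let $\alpha_B=\sum_{i\in B}\alpha_i$. Set
$e_Be_C=(-y)^{\langle\alpha_B,\alpha_C\rangle}e_{B\cup C}$ if $B$ and $C$ are
disjoint, and $e_Be_C=0$ otherwise. Then \eqref{cluster} and \eqref{defg} give
\begin{equation}\label{labelled}
1+\sum_{k\ge1}\ \sum_{i_1,\dots,i_k\ \rm distinct}
\frac{D(a|_{i_1,\dots,i_k})}{\kappa^k}\,e_{i_1}\cdots e_{i_k}
=\prod_B^{\nearrow}\Big(1+\frac{g(a|_B,c^B)}{\kappa}\,e_B\Big)\ ,
\end{equation}
with the factors ordered by increasing $\mu_c(B)$. Take for $c$ a small generic
deformation of $(\zeta(\alpha_i))_i$. The factors with a given value of
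$\mu(\alpha_B)$ are then adjacent, and they commute because the $\alpha_B$ are
proportional. Since $e_B^2=0$, the right-hand side equals
\begin{equation}\label{labelledexp}
\prod_\mu^{\nearrow}\exp\Big(\frac1\kappa\sum_{\mu(\alpha_B)=\mu}
g(a|_B,c^B)\,e_B\Big)\ .
\end{equation}
This product determines its exponents, by induction on $|B|$, and the left-hand
side of \eqref{labelled} does not involve $c$. Hence $g$ is independent of the
deformation of $c$, as announced.

Finally, take the coefficient of $e_{\{1,\dots,n\}}$ and average over $\eta$. By
property ii) of a deformation rule, each $g$ in \eqref{labelledexp} is replaced
by $\gC$. Multiply by
$\frac1{n!}\prod_i\bar\Omega_{\rm tot}(\alpha_i)\,x^{\sum\alpha_i}$ and sum over
all tuples. The multinomial count of the labellings turns $1/n!$ into
$\prod_l1/|B_l|!$, so each cluster sums to \eqref{CBF}. Writing $\bar D$ for the
average of $D$, we arrive at
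\begin{equation}\label{trapformula}
\cA[\OmC,\zeta]=1+\sum_{n\ge1}\sum_{\alpha_1,\dots,\alpha_n}
\frac{\bar D(\alpha_1,\dots,\alpha_n)}{\kappa^n}\,
(-y)^{\sum_{i<j}\alpha_{ij}}\prod_{i=1}^n\bar\Omega_{\rm tot}(\alpha_i)\
x^{\alpha_1+\dots+\alpha_n}\ .
\end{equation}

\subsection{The minimal modification as a regularity condition}\label{sec_crit}

The $\alpha_{ij}$ are integers and $\sum|\eta_{ij}|<1$. By \eqref{Dvanish}, only
terms with $\sum_{i<j}\alpha_{ij}\ge0$ therefore contribute to
\eqref{trapformula}. Moreover $\bar\Omega_{\rm tot}(\alpha)=s_{\alpha,1}+O(y)$,
because both $H$ and the coefficients with $m>1$ in \eqref{rational} are $O(y)$.
Since $1/\kappa=O(y)$, only the term $n=1$ survives in $\kappa\cA_\gamma$ at
$y=0$. This gives the existence part of the following criterion.

\begin{quote}\itshape
Let $\Lambda$ be any ring with Adams operations as above, and let
$S(\gamma)\in\Lambda$ be given for all charges. There is exactly one family of
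symmetric Laurent polynomials $\Omega(\gamma)\in\Lambda[y,y^{-1}]$ such that
\begin{equation}\label{criterion}
\kappa\,\cA_\gamma[\Omega,\zeta]=S(\gamma)+O(y)\qquad\text{for all }\gamma\ .
\end{equation}
It is obtained from $\OmC(\gamma;\zeta)$ by the substitution
$s_{\beta,m}\mapsto\psi_mS(\beta)$.
\end{quote}

For uniqueness, suppose that two such families agree on all $\beta<\gamma$. By
triangularity, their difference at $\gamma$ is $O(y)$. It is also a symmetric
Laurent polynomial, so it vanishes. In particular, $\OmC$ does not depend on the
deformation rule.

\section{Single-centered invariants from intersection cohomology}\label{sec_higgs}

We now turn to the Higgs branch. We verify \eqref{criterion} at $W=0$, in a ring
$\Lambda$ of sheaves, and restore the superpotential at the end.

\subsection{Quiver moduli spaces and the refined index}\label{sec_index}

Consider any finite quiver, with $n_{k\ell}$ arrows from node $k$ to node
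$\ell$. We allow $k=\ell$, and arrows in both directions. Its Euler form and
pairing are
\begin{equation}
\chi(\alpha,\beta)=\sum_k\alpha^k\beta^k-\sum_{k,\ell}n_{k\ell}\,
\alpha^k\beta^\ell\ ,\qquad
\langle\alpha,\beta\rangle=\chi(\beta,\alpha)-\chi(\alpha,\beta)\ .
\end{equation}
Let $R_\gamma$ be the vector space of representations of dimension $\gamma$, and
$G_\gamma$ the complexified gauge group. A representation is semistable if no
subrepresentation has larger slope. The moduli space $M^\zeta_\gamma$ of
semistable representations admits a projective map
\begin{equation}
\pi:M_\gamma^\zeta\to X_\gamma=R_\gamma/\!\!/G_\gamma\ .
\end{equation}
No F-terms are imposed in either space. Let $\cI^\zeta_\gamma$ be the
intersection complex of $M_\gamma^\zeta$ if stable representations exist, and
zero otherwise. Both $\cI^\zeta_\gamma$ and $\cI_\gamma$ have rational
coefficients and are normalized to be perverse. Direct images are derived.

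A superpotential $W$ is a linear combination of traces along oriented cycles.
Let $\phi_W$ be its vanishing cycle functor, summed over all critical values and
normalized to preserve perverse sheaves. The refined index is the Poincar\'e
polynomial of the BPS cohomology of \cite{DM},
\begin{equation}\label{defindex}
\Omega(\gamma;\zeta;y)=\sum_k\dim H^k(M^\zeta_\gamma,\phi_W\cI^\zeta_\gamma)\,
(-y)^{-k}\ .
\end{equation}
Two remarks relate this to the definition used in \cite{Corfu,MPS14}:
\begin{itemize}
\item[i)] For $W=0$, \eqref{defindex} counts intersection cohomology classes
\cite{MR}.
\item[ii)] For primitive $\gamma$, the space $M_\gamma^\zeta$ is smooth and the
Higgs branch $\cM_H$ is the critical scheme of $W$. If $\cM_H$ is smooth of
dimension $d$, then $\phi_W\cI_\gamma^\zeta=\mathcal L[d]$, where $\mathcal L$
is the $\IZ_2$ local system of orientations of the normal bundle with its
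Hessian form. When $\mathcal L$ is trivial and $\cM_H$ is compact,
\eqref{defindex} equals $\sum_pb_p(\cM_H)(-y)^{p-d}$. Triviality holds if
$H^1(\cM_H,\IZ_2)=0$, or if the normal bundle has an isotropic subbundle of half
its rank. The latter covers the complete intersections of \cite{Corfu}, where
the subbundle is spanned by the arrows which act as Lagrange multipliers.
\end{itemize}

We shall use the stratification of $X_\gamma$ by representation type \cite{LP}.
A point $x$ corresponds to a representation $\bigoplus_iE_i^{\oplus m_i}$, where
the $E_i$ are distinct simple representations of dimensions $\beta_i$. Its
stabilizer is $G_x=\prod_iGL(m_i)$. Its stratum is smooth of dimension
$\sum_ie_{ii}$, where
\begin{equation}\label{ext}
e_{ij}=\dim{\rm Ext}^1(E_i,E_j)=\delta_{ij}-\chi(\beta_i,\beta_j)\ge0\ .
\end{equation}

\subsection{Wall-crossing for sheaves}

The direct sum of representations is a finite map $\oplus:X\times X\to X$ on
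$X=\bigsqcup_{\gamma\in\IN^K}X_\gamma$ \cite{MR}. Semisimple perverse sheaves on
$X$ therefore form a symmetric tensor category under the convolution
$P*P'=\oplus_*(P\boxtimes P')$. Let $\Lambda$ be its Grothendieck ring with
rational coefficients, which has a basis of simple perverse sheaves. A sum of
shifted simple objects has a class in $\Lambda[y,y^{-1}]$, with
$[P[k]]=(-y)^k[P]$. The Adams operations are defined as usual by
\begin{equation}\label{adams}
\sum_{n\ge0}[\Sym^nP]\,u^n=\exp\sum_{m\ge1}\frac{u^m}{m}\,\psi_m[P]\ .
\end{equation}
With the Koszul sign rule and $\psi_my=y^m$, the same formula holds for shifted
objects. By the decomposition theorem and the relative hard Lefschetz theorem
\cite{BBD,Saito}, the class
\begin{equation}
\mathbf\Omega^\zeta(\gamma)=[\pi_*\cI^\zeta_\gamma]\in\Lambda[y,y^{-1}]
\end{equation}
is well defined and symmetric.

Let $p:[R_\gamma/G_\gamma]\to X_\gamma$ be the map from the stack of all
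representations, and let $\cB_\gamma=p_*\IQ[-\chi(\gamma,\gamma)]$. In any
bounded range of degrees, $p_*\IQ$ agrees with $q_*\IQ$, where $q$ is the
projective map to $X_\gamma$ from a smooth moduli space of framed
representations with large framing \cite[\S4.1]{DM}. The perverse cohomology
sheaves of $\cB_\gamma$ are thus semisimple, and $\cB_\gamma$ has the same
ordinary cohomology sheaves as their shifted direct sum. They define a class
$[\cB_\gamma]\in\Lambda((y^{-1}))$.

We need two theorems of Davison and Meinhardt, in the case $W=0$. Let
$\cB^\zeta_\gamma$ be the analogue of $\cB_\gamma$ on $M_\gamma^\zeta$ for the
semistable stack. The following hold after passing to total perverse cohomology:
\begin{itemize}
\item[i)] \cite[Theorem A]{DM} The sum of the unit object and of all
$\cB_\gamma^\zeta$ of slope $\mu$ is the symmetric algebra on
$\bigoplus_{\mu(\gamma)=\mu}\cI^\zeta_\gamma\otimes H^*(B\IC^\times)[-1]$.
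\item[ii)] \cite[Theorem B]{DM} $\cB_\gamma$ is the sum of the objects
$(\pi_*\cB^\zeta_{\alpha_1}*\dots*\pi_*\cB^\zeta_{\alpha_n})
[\sum_{i<j}\alpha_{ij}]$ over all decompositions $\gamma=\sum\alpha_i$ with
$\mu(\alpha_1)<\dots<\mu(\alpha_n)$.
\end{itemize}
The class of $H^*(B\IC^\times)[-1]$ is $1/\kappa$, so these combine into
\begin{equation}\label{sheafWC}
[\cB_\gamma]=\cA_\gamma[\mathbf\Omega^\zeta,\zeta]\ .
\end{equation}
In particular, only finitely many simple objects occur in $\cB_\gamma$, and
their multiplicities are rational functions of $y$. The cohomological grading
gives the expansion of these functions at $y=\infty$. We need their behavior at
the opposite point $y=0$.

\subsection{Regularity at $y=0$}

We claim that
\begin{equation}\label{regular}
\kappa\,[\cB_\gamma]=[\cI_\gamma]+O(y)\ .
\end{equation}
Write $\kappa[\cB_\gamma]-[\cI_\gamma]=\sum_Pr_P(y)[P]$, a finite sum over
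simple perverse sheaves. Suppose that the smallest order $\nu$ of the $r_P$ at
$y=0$ satisfies $\nu\le0$, and let $Z$ be the support of a sheaf $P_0$ which
attains it. Choose a smooth dense open subset $Z^\circ\subset Z$, contained in
one stratum, on which the cohomology sheaves of $\cI_\gamma$ and of all the $P$
are locally constant. For $x\in Z^\circ$ and $h\in\pi_1(Z^\circ,x)$, consider
the graded trace
\begin{equation}
T_h(P)=\sum_k\Tr\big(h\,|\,\cH^k(P)_x\big)\,(-y)^{-k}\ .
\end{equation}
If $P$ has support $Z$, then $T_h(P)=(-y)^{\dim Z}\Tr(h|L_P)$, where $L_P$ is an
irreducible local system which determines $P$. For any other simple $P$, the
support condition for intersection complexes gives $\cH^k(P)_x=0$ for
$k\ge-\dim Z$, so that $T_h(P)=O(y^{\dim Z+1})$.

Let $r_{P,\nu}$ be the coefficient of $y^\nu$ in $r_P$. Up to a sign, the
coefficient of $y^{\nu+\dim Z}$ in $\kappa T_h(\cB_\gamma)-T_h(\cI_\gamma)$ is
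then
\[
\sum_{{\rm supp}\,P=Z}r_{P,\nu}\Tr(h|L_P)\ .
\]
Characters of distinct irreducible representations are linearly independent, and
$r_{P_0,\nu}\ne0$, so this coefficient is non-zero for some $h$. We shall reach
a contradiction by showing that, for all $h$,
\begin{equation}\label{bound}
\kappa\,T_h(\cB_\gamma)-T_h(\cI_\gamma)=O(y^{\dim Z+1})\ .
\end{equation}

By Luna's slice theorem \cite{Luna}, the preimages under $p$ of a basis of
neighborhoods of $x$ are quotients by $G_x$ of star-shaped open sets in a linear
representation. Hence
\begin{equation}\label{stalk}
\cH^*(p_*\IQ)_x=H^*(BG_x)\ .
\end{equation}
This is a polynomial ring, with one generator of degree $2k$ for each $i$ and
each $1\le k\le m_i$. The monodromy $h$ acts on it by a graded ring
automorphism. Let $\lambda_{ik}\ne0$ be its eigenvalues on the generators modulo
decomposable elements. Then
\begin{equation}\label{trace}
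T_h(\cB_\gamma)=(-y)^{-\chi(\gamma,\gamma)}\prod_i\prod_{k=1}^{m_i}
\frac1{1-\lambda_{ik}\,y^{-2k}}\ .
\end{equation}
By \eqref{ext}, the order of this rational function at $y=0$ is
\begin{equation}
-\chi(\gamma,\gamma)+\sum_im_i(m_i+1)=\sum_{i,j}m_im_je_{ij}+\sum_im_i
\ \ge\ \dim Z+\sum_im_i\ .
\end{equation}

If $x$ is not simple, then $\sum m_i\ge2$ and
$\kappa T_h(\cB_\gamma)=O(y^{\dim Z+1})$. In this case $\cI_\gamma$ either
vanishes or has support strictly larger than $Z$, so \eqref{bound} holds. If $x$
is simple, the product in \eqref{trace} has a single factor. Its eigenvalue is
$1$, since the generator is the restriction of a class on $BG_\gamma$. Then
$\kappa T_h(\cB_\gamma)=(-y)^{1-\chi(\gamma,\gamma)}$. This equals
$T_h(\cI_\gamma)$, because $X_\gamma$ is smooth of dimension
$1-\chi(\gamma,\gamma)$ at $x$. This proves \eqref{bound}, and hence
\eqref{regular}.

By \eqref{sheafWC} and \eqref{regular}, the family $\mathbf\Omega^\zeta$
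satisfies \eqref{criterion} with $S(\gamma)=[\cI_\gamma]$. We obtain the
\emph{Coulomb branch formula for sheaves},
\begin{equation}\label{sheafCBF}
[\pi_*\cI^\zeta_\gamma]=\OmC(\gamma;\zeta)
\Big|_{s_{\beta,m}=\psi_m[\cI_\beta]}\ .
\end{equation}
Thus the sum over collinear solutions, with its minimal modification, computes
the summands in the decomposition theorem for $\pi$.

\subsection{Restoring the superpotential}\label{sec_W}

Consider the functor $P\mapsto H^*(X,\phi_WP)$. The functor $\phi_W$ commutes
with proper direct images, and $W$ is additive under $\oplus$. By the
Thom--Sebastiani isomorphism \cite{Massey}, convolutions are therefore sent to
tensor products, compatibly with permutations of the factors
\cite[Proposition 3.11]{DM}. It follows that
\begin{equation}
\Phi_W[P]=\sum_k\dim H^k(X,\phi_WP)\,(-y)^{-k}
\end{equation}
defines a ring homomorphism $\Lambda[y,y^{-1}]\to\IQ[y,y^{-1}]$ which commutes
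with the $\psi_m$. It sends $[\pi_*\cI_\gamma^\zeta]$ to the index
\eqref{defindex}. Applying it to \eqref{sheafCBF}, we find for every $W$ that
\begin{equation}\label{main}
\Omega(\gamma;\zeta;y)=\OmC(\gamma;\zeta)\Big|_{s_{\beta,m}=\OmS(\beta;y^m)}\ ,
\qquad \OmS(\beta;y)=\Phi_W[\cI_\beta]\ .
\end{equation}
This is result i). The definition of $\OmS$ does not involve $\zeta$.

We say that $W$ has \emph{no flat directions} if, for every charge $\beta$, the
equations $\partial W=0$ have finitely many semisimple solutions of dimension
$\beta$ up to isomorphism. In other words, the Higgs branch at $\zeta=0$ is a
finite set, and the Higgs branch at any $\zeta$ is then compact.

This condition holds for generic $W$. As in \cite{MPS14}, let $W$ range over a
finite-dimensional space $\mathcal W$ of superpotentials which generates the
ring of functions on each $X_\beta$. Cycles of bounded length provide such a
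space \cite{LP}. Then $X_\beta$ is embedded in the dual space $\mathcal W^*$.
The conormal bundle of each stratum has dimension $\dim\mathcal W$, so its
projection to $\mathcal W$ has finite fibers over a dense open set. For $W$ in
the intersection of these open sets, the restriction of $W$ to each stratum has
finitely many critical points. By the slice theorem, the stratum through a
semisimple representation lifts locally to $R_\beta$. Every semisimple solution
of $\partial W=0$ therefore gives one of these critical points.

Assume now that $W$ has no flat directions. Over the simple locus, the framed
moduli space is a bundle of projective spaces, so $\cI_\beta$ is a shifted
direct summand of $q_*\IQ$. Hence $\phi_W\cI_\beta$ is a shifted summand of
$q_*\phi_W\IQ$, and is supported on the image of $\{\partial W=0\}$ in
$X_\beta$. This image is finite, since the semisimplification of a solution is
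again a solution. A perverse sheaf with finite support has cohomology only in
degree zero. We have proved the conjecture:

\begin{quote}\itshape
For any quiver, and any superpotential without flat directions, the Coulomb
branch formula \eqref{main} holds for all dimension vectors and in all chambers,
with
\begin{equation}\label{mainS}
\OmS(\gamma;y)=\dim H^0(X_\gamma,\phi_W\cI_\gamma)\in\IN\ .
\end{equation}
\end{quote}

We add three remarks:
\begin{itemize}
\item[i)] Taking $\Lambda=\IQ$ in \eqref{criterion} gives the closed formula
\begin{equation}\label{limit}
\OmS(\gamma)=\lim_{y\to0}\ (y^{-1}-y)\,\cA_\gamma[\Omega,\zeta]\ .
\end{equation}
It extracts $\OmS$ from the indices in any one chamber, without computing $\gC$
or $H$.
\item[ii)] An inhomogeneous $W$ may have isolated vacua away from the origin of
$X_\gamma$, which one often discards. This amounts to replacing
$H^*(X,\phi_WP)$ by the stalk at the origin, both in \eqref{defHS} and in the
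index. The proof is unchanged, since the only point of
$X_\alpha\times X_\beta$ above the origin is $(0,0)$.
\item[iii)] Flat directions must be excluded. For $W=0$, the top power of $y$ in
$\OmS(\gamma;y)$ is $y^{\dim X_\gamma}$ whenever simple representations exist.
\end{itemize}

\subsection{Hodge numbers}

The conjecture in \cite{MPS14} also keeps track of Hodge numbers. The results of
\cite{DM} used above are proved there for monodromic mixed Hodge modules, with
the shift $[-1]$ replaced by the half Tate twist $\IL^{1/2}$. We may thus take
for $\Lambda$ the ring spanned by simple polarizable Hodge modules, twisted to
weight zero. Then $\mathbf\Omega^\zeta$ is still symmetric, and \eqref{sheafWC}
still holds.

The isomorphism \eqref{stalk} is a restriction map, so it respects Hodge
structures, and the stalks of $\cB_\gamma$ are sums of powers of $\IL^{1/2}$. On
a dense open subset of its support, each simple constituent of $\cB_\gamma$ is
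therefore a twist of a variation of Hodge structure of type $(0,0)$. The same is
true of $\cI_\gamma$. Such a module is determined by its underlying perverse
sheaf, which is simple. Hence \eqref{regular}, and with it \eqref{sheafCBF},
holds for Hodge modules.

Now refine $\Phi_W$ by giving the weight $(-y)^{-k}t^{2p-k}$ to a class of
degree $k$ and Hodge degree $p$. Here $p$ is the fractional degree of the Hodge
spectrum, which is additive under tensor products and equals $\frac12$ for
$\IL^{1/2}$. In the smooth case of \S\ref{sec_index}, with $\mathcal L$ trivial,
the index becomes the Dolbeault polynomial
$\sum h^{p,q}(\cM_H)(-y)^{p+q-d}t^{p-q}$. Without flat directions, \eqref{main}
then holds with $s_{\beta,m}=\OmS(\beta;t^m)$, where
\begin{equation}
\OmS(\beta;t)=\sum_p\dim{\rm Gr}_F^p\,\HS(\beta)\ t^{2p}
\end{equation}
is independent of $y$ and $\zeta$ and has non-negative coefficients.

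\section{Applications}\label{sec_app}

We first use the geometry to establish properties of the Coulomb branch formula
which hold for any charge lattice. We then describe the single-centered states
on the Higgs branch.

\subsection{Chamber independence and positivity}\label{sec_pos}

Given $\Gamma$ and $\gamma_{\max}$, form an auxiliary quiver with one node for
each charge $\beta$. Give it $\max(\langle\beta,\beta'\rangle,0)$ arrows from
$\beta$ to $\beta'$, and one arrow from each node to itself. The linear map
$\tau$ which sends the node $\beta$ to the charge $\beta$ preserves the pairing.
We apply Section~\ref{sec_higgs} to this quiver, with the linear form
$\rho\circ\tau$ and generic FI parameters $\tilde\zeta$ close to
$\zeta\circ\tau$.

For a dimension vector $\delta$, let
$Y_\delta=\prod_\beta\Sym^{\delta_\beta}\IC\subset X_\delta$ be the locus of
sums of one-dimensional representations, and let $Y=\bigsqcup Y_\delta$. Let
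$\varepsilon:\Lambda\to\Lambda$ fix the simple objects supported in $Y$ and kill
the others. We have $\oplus^{-1}(Y)=Y\times Y$. Moreover, as $\oplus$ is finite,
the support of any summand of a convolution of simple objects is the full image
of the product of their supports. Hence $\varepsilon$ is a ring homomorphism
which commutes with the $\psi_m$. It kills $[\cI_\delta]$ unless $\delta$ is a
node $\beta$, in which case $\cI_\delta$ is the sheaf $J_\beta=\IQ_{\IC}[1]$.

Apply $\varepsilon$ and the substitution $x^\delta\mapsto x^{\tau\delta}$ to
\eqref{sheafWC} and \eqref{regular}. In the ordered product, factors with equal
$\mu(\tau\delta)$ are adjacent and commute. The symmetric Laurent polynomials
\[
\Omega'(\gamma)=\sum_{\tau\delta=\gamma}
\varepsilon[\pi_*\cI_\delta^{\tilde\zeta}]
\]
therefore satisfy
\begin{equation}\label{aux}
\kappa\,\cA_\gamma[\Omega',\zeta]
=\kappa\sum_{\tau\delta=\gamma}\varepsilon[\cB_\delta]=[J_\gamma]+O(y)\ .
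\end{equation}
By \S\ref{sec_crit}, $\Omega'$ is the image of $\OmC$ under
$s_{\beta,m}\mapsto\psi_m[J_\beta]$.

This substitution is injective. To see this, regard the $s_{\beta,m}$ as power
sums, and let ${\sf s}_\lambda[\beta]$ be the corresponding Schur functions. The
products $\prod_\beta{\sf s}_{\lambda_\beta}[\beta]$ form a basis of
$\Lambda_{\rm u}$. Each is sent to an isotypic multiplicity sheaf of the direct
image of the shifted constant sheaf under
$\prod_\beta\IC^{\delta_\beta}\to Y_\delta$, where
$\delta_\beta=|\lambda_\beta|$. These are the intersection complexes attached to
the irreducible representations of $\prod_\beta S_{\delta_\beta}$, and they are
simple and pairwise distinct. Three consequences follow.

\begin{itemize}
\item[i)] The middle term in \eqref{aux} does not involve $\zeta$, so
$\cA[\OmC,\zeta]$ is independent of $\zeta$. By \eqref{trapformula}, this series
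determines $\OmT$ recursively, with coefficients independent of $\zeta$. Hence
\emph{the functions $H$ are independent of the FI parameters}.

\item[ii)] The difference $\OmC-\OmT$ is at least quadratic in the
$s_{\beta,m}$, so $H$ vanishes for a single $\beta$. The coefficient of
$s_{\beta_1,m_1}s_{\beta_2,m_2}$ in this difference involves only the
two-centered indices of multiples of $\beta_1$ and $\beta_2$. These vanish
identically if $\langle\beta_1,\beta_2\rangle=0$, and otherwise they all vanish
on one side of the wall $\mu(\beta_1)=\mu(\beta_2)$. By i), \emph{$H$ vanishes
for fewer than three $\beta_i$}.

\item[iii)] By the relative hard Lefschetz theorem, the multiplicity of a simple
object in $\pi_*\cI_\delta^{\tilde\zeta}$ is an $SU(2)$ character. Hence
\begin{equation}\label{schur}
\OmC(\gamma;\zeta)=\sum_{\sum_\beta|\lambda_\beta|\beta=\gamma}
\Tr_{V_\lambda}(-y)^{2J_3}\ \prod_\beta{\sf s}_{\lambda_\beta}[\beta]
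\end{equation}
for finite-dimensional $SU(2)$ representations $V_\lambda$ which depend only on
the pairing and on $\zeta$.
\end{itemize}
For a quiver without flat directions, the index is thus the character of
$\bigoplus_\lambda V_\lambda\otimes\bigotimes_\beta
S^{\lambda_\beta}\HS(\beta)$, where $S^{\lambda_\beta}$ is the Schur functor and
$SU(2)$ acts only on $V_\lambda$. All the angular momentum is carried by the
configurational factor.

\subsection{Pure-Higgs states}

By \eqref{defHS}, $\OmS(\gamma)$ vanishes unless the quiver, without relations,
has a simple representation of dimension $\gamma$. In particular, the support of
$\gamma$ must be strongly connected. For a quiver without oriented cycles only
the nodes remain, each with $\OmS=1$, and we recover the result of \cite{MPS13}.

Suppose that simple representations exist and that $W$ has no flat directions.
Simple representations are stable for every $\zeta$, so $\pi$ is birational.
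Thus $\cI_\gamma$ is the only summand of $\pi_*\cI_\gamma^\zeta$ with full
support, and it lies in perverse degree zero. By \eqref{sheafCBF}, every summand
occurs in a convolution of the $\cI_\beta$, so its vanishing cycles have finite
support. Consequently
\begin{equation}
H^k(M_\gamma^\zeta,\phi_W\cI_\gamma^\zeta)
=H^0\big(X_\gamma,\phi_W\,{}^p\cH^k(\pi_*\cI_\gamma^\zeta)\big)\ ,
\end{equation}
and $\HS(\gamma)$ is a canonical direct summand of the middle cohomology in
every chamber. A class of degree $j>0$ on $M_\gamma^\zeta$ acts through a map
${}^p\cH^0\to{}^p\cH^j$. This map vanishes on $\cI_\gamma$, since its target has
no summand with full support. In particular, the states in $\HS(\gamma)$ are
Lefschetz singlets. This identifies the `absolutely stable' classes asked for in
\cite{MPS13}.

\subsection{The three-node quiver}

As an illustration, take the cyclic quiver $1\to2\to3\to1$ with $a,b,c\geq 1$
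arrows, a generic cubic superpotential and $\gamma=(1,1,1)$. Choose
$\mu(\gamma_1)>\mu(\gamma_2)>\mu(\gamma_3)$. The two-node moduli spaces are then
$\IP^{a-1}$, $\IP^{b-1}$ and the empty set, and \eqref{defA} gives
\begin{equation}
\kappa\cA_\gamma=\Omega(\gamma;\zeta;y)+\frac{(-1)^{a+b+c}}{\kappa^2}
\big(y^{a+c-b}+y^{b+c-a}-y^{c-a-b}\big)\ .
\end{equation}
When the triangle inequalities hold, the first two terms in the bracket
contribute $O(y)$. The only symmetric Laurent polynomial compatible with
\eqref{limit} is then
\begin{equation}
\Omega(\gamma;\zeta;y)=\OmS(\gamma)+\frac{(-1)^{a+b+c}}{\kappa^2}
\big(y^{a+b-c}+y^{c-a-b}-y^{r}-y^{-r}\big)\ ,
\end{equation}
where $r\in\{0,1\}$ is the parity of $a+b+c$. The last two terms are the minimal
modification of \cite{MPS11,Corfu}.

We can also evaluate \eqref{mainS} directly. Here $X_\gamma$ is the cone over
$\Sigma=\IP^{a-1}\times\IP^{b-1}\times\IP^{c-1}$. The superpotential is a linear
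function on it, which cuts out a smooth hyperplane section
$\Sigma_W\subset\Sigma$. The stalk of $\cI_\gamma$ at the vertex is the
primitive cohomology of $\Sigma$, and the Milnor fiber has the homotopy type of
$\Sigma\setminus\Sigma_W$. Taking Euler numbers $e$, we get
\begin{equation}
\OmS(\gamma)=(-1)^{a+b+c}\big(\dim H^*_{\rm prim}(\Sigma)-e(\Sigma)
+e(\Sigma_W)\big)\ .
\end{equation}
For $a=b=c=2,3,4$ this gives $3-8+6=1$, $-(7-27+18)=2$ and $12-64+72=20$. The
corresponding indices are $2$, $-y^{-1}+2-y$ and $y^{-2}+22+y^2$. These are
indeed the Poincar\'e polynomials of the Higgs branches, which are two points,
an elliptic curve and a K3 surface.

\section{Conclusion and open problems}

We have shown that the Coulomb branch formula for quivers expresses the
decomposition theorem for the map $M_\gamma^\zeta\to X_\gamma$ which turns off
the FI parameters. The summand with full support gives the single-centered
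states, and the other summands give their bound states. The minimal modification
hypothesis reflects the support condition for intersection complexes.
Single-centered states carry no angular momentum because a perverse sheaf with
finite support lies in a single degree.

Two further properties proposed for $\OmS$ are not proved here. One is that
$\OmS(\gamma)$ vanishes unless the constituents admit a scaling solution in
$\IR^3$ \cite[\S2.4]{MPS14}; we have only shown that a simple representation
must exist. The other is the transformation law under generalized mutations
\cite{MPSmut}. Both are now questions about the explicit spaces \eqref{defHS}.
It would also be interesting to construct the representations $V_\lambda$ in
\eqref{schur} by quantizing the multi-centered phase space.

Finally, our geometric argument is confined to quivers, and does not establish
the formula for compact Calabi--Yau vacua. There, the charges of the
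constituents need not lie in a fixed cone, and the regularity of the metric
restricts the allowed configurations. An analogue of \eqref{limit} in that
setting would isolate the quantity to be compared with the quantum entropy of a
single black hole.

\end{document}
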